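\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp distortion exponents for monotone maps]{Sharp distortion exponents for the fibers of monotone Sobolev maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a proper monotone $W^{1,n}_{\loc}$-surjection of finite distortion between domains in $\R^n$, $n\ge3$. We prove that if $K_f\in L^1_\loc$ for even $n$, or $K_f\in L^{n/(n-1)}_\loc$ for odd $n$, then preimages of balls are topological balls and $f$ is a uniform limit of homeomorphisms. For each smaller exponent we construct a map for which the preimage of a ball has nontrivial homology in all degrees $1,\dots,n-2$. We also find the critical exponent in $W^{1,q}_\loc$ for every $q>n$. This gives the sharp form of a theorem of Kangasniemi and Onninen, and corrects that theorem in the middle degrees of odd dimensions.
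\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Omega$ and $\Omega'$ are domains in $\R^n$ and $n\ge3$. A map $f\in W^{1,n}_\loc(\Omega,\R^n)$ has \emph{finite distortion} if $|Df|^n\le KJ_f$ almost everywhere for some finite measurable $K\ge1$. The least such function is denoted by $K_f$. A continuous map is \emph{monotone} if its fibers are connected, and \emph{proper} if compact sets have compact preimages. We call $f\colon\Omega\to\Omega'$ \emph{admissible} if it is a proper, continuous, monotone surjection of finite distortion in $W^{1,n}_\loc$.

Monotone maps model deformations that may compress matter but do not fold it. In the plane they are the uniform limits of homeomorphisms \cite{Youngs}. In space this fails: Bing \cite{Bing} found a monotone map of $\R^3$ with two linked circles among its fibers. Integrability of the distortion restricts such behavior. An admissible map with $K_f\in L^{n-1}_\loc$ is a homeomorphism, and for $1/(n-1)\le p<n-1$ the condition $K_f\in L^p_\loc$ forces all fibers to be $\cH^{n/(p+1)}$-null; see \cite{HM1,HK1} and \cite[Theorem 1.1]{KO}.

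Kangasniemi and Onninen studied the topology of the fibers in this range. Their main theorem \cite[Theorem 1.3]{KO} asserts that $H_k(f^{-1}B;\R)=0$ for all balls $B\Subset\Omega'$ if $1\le k\le n-2$ and $K_f\in L^{p(n,k)}_\loc$, where
\begin{equation}\label{eq:KO}
p(n,k)=\frac{n-k-1}{k+1}\ \ \Bigl(k<\frac n2\Bigr),\qquad
p\Bigl(n,\frac n2\Bigr)=1,\qquad
p(n,k)=\frac{k-1}{n-k+1}\ \ \Bigl(k>\frac n2\Bigr).
\end{equation}
To cover all degrees this requires the exponent $(n-2)/2$. They left open whether \eqref{eq:KO} is sharp for $n\ge4$. We determine the sharp exponent for all $n$ and $k$.

\subsection{The critical exponent}

For $n\le q\le\infty$ put
\[
p_*(n,q)=\begin{cases}1,&n\text{ even or }q=\infty,\\ q/(q-1),&n\text{ odd and }q<\infty.\end{cases}
\]

\begin{thm}\label{thm:main}
Let $n\ge3$ and $n\le q\le\infty$. Suppose that $f\colon\Omega\to\Omega'$ is admissible, $f\in W^{1,q}_\loc$, and $K_f\in L^{p_*(n,q)}_\loc(\Omega)$. Then for every open $V\subset\Omega'$ and every continuous $\delta\colon f^{-1}V\to(0,\infty)$ there is a homeomorphism $g\colon f^{-1}V\to V$ with $|g-f|<\delta$.

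In particular, for every ball $B\subset\Omega'$ the set $f^{-1}B$ is homeomorphic to $\B^n$, and $H_k(f^{-1}B;\Z)=0$ for all $k\ge1$.
\end{thm}

For $q=n$, which is the setting of \cite{KO}, the exponent is $1$ in even and $n/(n-1)$ in odd dimensions. It stays bounded as $n\to\infty$, and it determines the preimages up to homeomorphism, not only their real homology.

\subsection{Examples with nontrivial homology}

The exponent cannot be lowered, even if we ask only for the vanishing of one real homology group.

\begin{thm}\label{thm:examples}
Let $n\ge3$, $n\le q\le\infty$ and $0<p<p_*(n,q)$. There are a domain $\Omega\subset\R^n$ and an admissible $f\colon\Omega\to\R^n$ with $f\in W^{1,q}_\loc$ and $K_f\in L^p_\loc(\Omega)$ such that
\[
H_k(f^{-1}\B^n;\R)\ne0\qquad\text{for all }k=1,\dots,n-2.
\]
\end{thm}

If $n$ is odd and $k=(n\pm1)/2$, then $p(n,k)=(n-1)/(n+1)<1$. Theorem \ref{thm:examples} therefore shows that \emph{\cite[Theorem 1.3]{KO} is false in these cases}, which include $n=3$. The elementary Lipschitz map of Section \ref{sec:lip} is already a counterexample. The gap is in the proof of \cite[Lemma 2.6]{KO}. There a test form of degree $n-k$ is pushed forward with an estimate that needs $K_f\in L^{k/(n-k)}$, which is not assumed. (Our numbering for \cite{KO} follows the arXiv version.) In all other cases $p(n,k)\ge p_*(n,n)$, so the assertion of \cite{KO} is true and is contained in Theorem \ref{thm:main}. Our proofs do not use that lemma or its consequences.

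\subsection{Approximation by homeomorphisms}

Theorem \ref{thm:main} implies that every fiber is cellular. Taking $\delta$ small and tending to zero at the boundary, we also obtain the following.

\begin{cor}
Let $f\colon\B^n\to\B^n$ satisfy the assumptions of Theorem \ref{thm:main} and extend continuously to $\overline{\B^n}$ with homeomorphic boundary values. Then $f$ is a uniform limit of homeomorphisms of $\overline{\B^n}$ with the same boundary values.
\end{cor}

This is the uniform approximation sought in \cite[Question 1.7]{KO}, in all dimensions, with $p_*$ in place of the exponent $1/2$ proposed there for $n=3$. We do not consider approximation in the Sobolev norm.

\subsection{Idea of the proofs}

Put $m=\lfloor n/2\rfloor$ and $\ell=n-m$. The hypotheses of Theorem \ref{thm:main} give $|Df|^{2\ell}/J_f\in L^1_\loc$. We show that, as a consequence, $f$ preserves intersection numbers of generic $\ell$-chains, with coefficients in any field. This controls homology in degree $m$. Since the fibers have dimension less than $n/2$, duality then controls all degrees. The fundamental group needs a separate estimate for the set of fibers with positive area. Linking in the middle dimension was used for Sobolev homeomorphisms in \cite{HM2,GH}, and duality arguments of this type are classical for cell-like maps \cite{Lacher}.

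The examples start from the collapse of figure-eights on parallel tori, which is the mechanism of Bing's map. This gives every $p<1$. In odd dimensions we then deform the collapsed hypersurface by a self-similar process. Each generation consists of $m$ contractions and $m-1$ foldings, the latter in the spirit of Nash's corrugations.

\section{Monotone maps of finite distortion}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:pi1} we assume that $f\colon\Omega\to\Omega'$ is admissible and that
\begin{equation}\label{eq:standing}
K_f\in L^1_\loc(\Omega),\qquad \Phi:=K_f|Df|^{2\ell-n}\in L^1_\loc(\Omega).
\end{equation}
Here $2\ell-n$ is $0$ or $1$, so \eqref{eq:standing} follows from the assumptions of Theorem \ref{thm:main} by H\"older's inequality. We write $F_y=f^{-1}\{y\}$. A point is \emph{regular} if $f$ is differentiable there and $J_f>0$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
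\item Almost every $x\in\Omega$ is regular. The fiber through a regular point is a singleton, and $f$ has degree one.
\item Almost every fiber is a singleton, null sets have null preimages, and $\int_{f^{-1}E}J_f=|E|$ for Borel sets $E\subset\Omega'$.
\item $\cH^{n/2}(F_y)=0$ for every $y$. In particular $\dim F_y<n/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiability almost everywhere, both Lusin conditions, and $J_f>0$ almost everywhere are standard; see \cite[Corollary 2.25, Theorems 4.5 and 4.13]{HK2} and \cite[Lemma 2.1]{KO}. A regular point is isolated in its connected fiber and has local degree one. This and the area formula give (1) and (2). Part (3) is the case $p=1$ of the theorem from \cite{HM1} and \cite[Theorem 1.1]{KO} quoted in the introduction. We use here and later that an $\cH^s$-null set has topological dimension less than $s$ \cite[Chapter VII]{HW}.
\end{proof}

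For $\eps,\delta>0$ let
\[
Z(\eps,\delta)=\{(x,x')\in\Omega^2:|f(x)-f(x')|<\eps,\ |x-x'|\ge\delta\}.
\]

\begin{lemma}\label{lem:offdiag}
For every compact $E\subset\Omega$ and every $\delta>0$,
\[
\lim_{\eps\to0}\eps^{-n}\iint_{E^2\cap Z(\eps,\delta)}|Df(x)|^\ell|Df(x')|^\ell\,dx\,dx'=0.
\]
\end{lemma}

\begin{proof}
Since $|Df|^{2\ell}=\Phi J_f$, the integrand is at most
\[
\tfrac12\bigl(\Phi(x)J_f(x')+\Phi(x')J_f(x)\bigr).
\]
By symmetry the expression is at most $\int_E\Phi\psi_\eps$, where $\psi_\eps(x)$ is $\eps^{-n}$ times the integral of $J_f$ over $\{x'\in E:(x,x')\in Z(\eps,\delta)\}$. By Lemma \ref{lem:basic}, $\psi_\eps\le|\B^n|$. If $x$ is regular, its fiber is a singleton, so $\psi_\eps(x)=0$ for small $\eps$. Dominated convergence finishes the proof.
\end{proof}

\section{Intersection numbers and acyclicity}

Fix a field $\F$ of coefficients. Chains in $\Omega$ are finite and simplicial unless stated otherwise. Let $X$ be a $d$-chain and $\Psi$ a continuous map from its support to $\R^d$ with no zero on $\partial X$. We write $\deg(\Psi,X)\in\F$ for the class of $\Psi_\#X$ in $H_d(\R^d,\R^d\setminus\{0\})$. Put
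\[
\Delta(x,x')=x-x',\qquad\Delta_f(x,x')=f(x)-f(x').
\]
Up to a sign depending only on dimensions, $\deg(\Delta,a\times b)$ is the intersection number of chains $a,b$ of complementary dimensions.

\begin{prop}\label{prop:degree}
Let $A,A'$ be $\ell$-chains in $\Omega$. If $n$ is even, put $\Psi=\Delta_f$ and $\Psi_0=\Delta$. If $n$ is odd, fix $\varphi\in C^\infty(\R^n)$ and put
\[
\Psi(x,x')=\bigl(\Delta_f(x,x'),\varphi(f(x))\bigr),\qquad
\Psi_0(x,x')=\bigl(\Delta(x,x'),\varphi(f(x))\bigr).
\]
If $\Psi$ has no zero on $\partial(A\times A')$, then $\deg(\Psi,A\times A')=\deg(\Psi_0,A\times A')$.
\end{prop}

\begin{proof}
The zeros of $\Psi_0$ are exactly the zeros of $\Psi$ on the diagonal, so both degrees are defined. Neither changes under small perturbations of $A$, $A'$ and $\varphi$. Move the vertices so that the simplices of $A$ and $A'$ are nondegenerate and mutually transversal. Then translate $A$ and $A'$ by small vectors and add a small constant to $\varphi$. For almost every choice of these three parameters, the following hold.
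\begin{enumerate}
\item[(a)] $\Psi_0$ has finitely many zeros $(x,x)$ on $A\times A'$. Each is interior to a product of two simplices, $x$ is regular, and the differential of $\Psi_0$ on that product is invertible.
\item[(b)] For a sequence $f_i$ of mollifications of $f$, we have $|Df_i|\to|Df|$ in $L^\ell$ on $A$ and on $A'$.
\item[(c)] For every $\delta>0$,
\[
\liminf_{\eps\to0}\eps^{-n}\int_{(A\times A')\cap Z(\eps,\delta)}|Df(x)|^\ell|Df(x')|^\ell\,d\cH^{2\ell}=0.
\]
\end{enumerate}
Indeed, (b) and (c) follow from Fubini's theorem, Fatou's lemma and Lemma \ref{lem:offdiag}. For even $n$ two simplices meet in at most one point, which is regular for almost every translation. For odd $n$ they meet in a segment. For almost every translation, $\varphi\circ f$ is absolutely continuous on this segment and almost every point of it is regular. Almost every level set of this function is then finite and consists of interior regular points where the derivative is nonzero. This proves (a).

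At a zero $(x,x)$ of $\Psi_0$, the differential of $\Psi$ is that of $\Psi_0$ followed by $Df(x)$ in the first $n$ coordinates. Since $J_f(x)>0$, the zero is isolated for $\Psi$ as well, with the same local degree. Remove small polyhedral neighborhoods of these zeros from $A\times A'$, and call the remaining chain $X$. We must show that $\deg(\Psi,X)=0$.

By compactness there are $\delta,\tau>0$ such that $|\Psi|>4\tau$ on $\partial X$ and on $X\cap\{|x-x'|\le\delta\}$. For $\eps<\tau$ let $R=\B^n(0,\eps/2)$ if $n$ is even, and $R=\B^n(0,\eps/2)\times(-\tau,\tau)$ if $n$ is odd. Define $\Psi_i$ like $\Psi$, with $f_i$ in place of $f$. For large $i$ we have $X\cap\Psi_i^{-1}R\subset Z(\eps,\delta)$, and $\deg(\Psi_i-u,X)=\deg(\Psi,X)$ for all $u\in R$.

On a product of simplices, Hadamard's inequality bounds the Jacobian of $\Psi_i$ by $C|Df_i(x)|^\ell|Df_i(x')|^\ell$. The measure of $R$ is a fixed multiple of $\eps^n$. By (b), (c) and the area formula, we can choose $\eps$ and then $i$ so that $\Psi_i(X)$ omits a point of $R$. Hence $\deg(\Psi,X)=0$.
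\end{proof}

\begin{prop}\label{prop:middle}
For every open $V\subset\Omega'$, the map $f_*\colon H_m(f^{-1}V)\to H_m(V)$ is injective.
\end{prop}

\begin{proof}
Suppose that an $m$-cycle $a$ is nontrivial in $f^{-1}V$, while $f_\#a$ bounds a singular chain in $V$. Choose a compact $S\subset V$ whose interior contains this chain and $f(a)$. By Poincar\'e duality, some locally finite $\ell$-cycle in $f^{-1}V$ has nonzero intersection number with $a$. Keep only its simplices that meet $f^{-1}S$. We obtain an $\ell$-chain $b$ with
\[
\partial b\cap f^{-1}S=\emptyset,\qquad\deg(\Delta,a\times b)\ne0.
\]
On the other hand $\deg(\Delta_f,a\times b)=0$, because $f_\#a$ bounds in $S$ and $f(\partial b)$ misses $S$. For even $n$ this contradicts Proposition \ref{prop:degree}.

Let $n$ be odd, so that $\ell=m+1$. The cycle $a$ bounds a chain in $\R^n$. Subdivide that chain finely and keep the simplices meeting $f^{-1}S$. This gives an $\ell$-chain $A$ in $\Omega$ with $\partial A=a+a'$, where $a'$ misses $f^{-1}S$. Choose $\varphi$ with $\varphi=1$ on $f(a)$ and $\varphi=-1$ outside $S$. We have
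\[
\partial(A\times b)=a\times b+a'\times b\pm A\times\partial b.
\]
On the first term $\varphi(f(x))=1$. At every zero of $\Delta_f$ or $\Delta$ on the other two terms, $\varphi(f(x))=-1$. Computing degrees as intersection numbers of the image of the boundary with the ray $\{0\}\times(0,\infty)$, we get
\[
\deg(\Psi,A\times b)=\pm\deg(\Delta_f,a\times b),\qquad
\deg(\Psi_0,A\times b)=\pm\deg(\Delta,a\times b).
\]
This again contradicts Proposition \ref{prop:degree}.
\end{proof}

We now pass to all degrees. Below, $H^*_c$ is Alexander--Spanier cohomology with compact supports; see \cite[Chapter 6]{Spanier}.

\begin{prop}\label{prop:acyclic}
For every ball $B\Subset\Omega'$, the set $f^{-1}B$ has the integral homology of a point.
\end{prop}

\begin{proof}
Let $V\subset\Omega'$ be open. Since $f$ has degree one, Poincar\'e duality shows that $f_*\colon H_i(f^{-1}V)\to H_i(V)$ is onto and $f^*\colon H^i_c(V)\to H^i_c(f^{-1}V)$ is injective. Moreover, $f^*$ is bijective in degree $i$ if and only if $f_*$ is bijective in degree $n-i$. For compact $T\subset\Omega'$, the map $f^*\colon H^i(T)\to H^i(f^{-1}T)$ is a direct limit of duals of the surjections $f_*$, so it is injective too.

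For $T$ open or compact, let $h^i(T)$ be the cokernel of $f^*\colon H^i_c(T)\to H^i_c(f^{-1}T)$. By injectivity, the exact sequences of pairs and the Mayer--Vietoris sequences pass to $h^*$. Proposition \ref{prop:middle} says that $h^\ell(V)=0$ for all open $V$. Lemma \ref{lem:basic}(3) gives $h^i(\{y\})=0$ for $i\ge\ell$.

We claim that $h^i(T)=0$ for all compact $T$ and all $i\ge\ell$. The exact sequence
\[
h^{\ell-1}(\Omega')\to h^{\ell-1}(T)\to h^\ell(\Omega'\setminus T)=0
\]
shows that every restriction map between compact sets is onto in degree $\ell-1$. By Mayer--Vietoris,
\begin{equation}\label{eq:glue}
h^i(T_1\cup T_2)\to h^i(T_1)\oplus h^i(T_2)
\end{equation}
is injective for $i=\ell$ and all compact $T_1,T_2$. By continuity of the cohomology theory, a class in $h^\ell(T)$ vanishes near each point of $T$. A finite cover and \eqref{eq:glue} show that the class is zero. Now \eqref{eq:glue} is injective for $i=\ell+1$, and the claim follows by induction.

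For open $V\Subset\Omega'$, the sequence $h^{i-1}(\partial V)\to h^i(V)\to h^i(\overline V)$ now gives $h^i(V)=0$ for $i>\ell$, and we know this for $i=\ell$. Thus $f_*$ is bijective over $V$ in degrees $\le m$. Letting balls shrink to $y$ gives $h^i(\{y\})=0$ for $i\le m$. Since $\ell\le m+1$, all fibers are acyclic. By the Vietoris--Begle theorem, $f^{-1}B$ is $\F$-acyclic. As $\F$ is an arbitrary field, it is $\Z$-acyclic.
\end{proof}

\section{The fundamental group and the proof of Theorem \ref{thm:main}}\label{sec:pi1}

Let $Y=\{y\in\Omega':\cH^2(F_y)>0\}$. This set is empty for $n\le4$ by Lemma \ref{lem:basic}(3). In the next three lemmas $n\ge5$, and
\[
j=m+1,\qquad b=\frac{n(n-4)}{n-2}<n-2,\qquad\mu(E)=\int_{f^{-1}E}(K_f+|Df|^n).
\]
The measure $\mu$ is locally finite and absolutely continuous on $\Omega'$.

\begin{lemma}\label{lem:content}
Let $\B^n(y,2r)\Subset\Omega'$, $X=f^{-1}\overline{\B^n(y,r)}$ and $\mu_0=\mu(\B^n(y,2r))$. Then $\cH^j_\infty(X)\le C\mu_0^{j/n}$. If $\cH^2_\infty(X)\ge H>0$, then $\mu_0\ge c(n,H)r^b$.
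\end{lemma}

\begin{proof}
Compose $f$ with a cutoff function of $\B^n(y,2r)$. We get a continuous compactly supported $u$ with $u=1$ on $X$. Since $|Df|^{n/2}=(K_fJ_f)^{1/2}$,
\[
\|Du\|_{n/2}\le C\mu_0^{1/n},\qquad\|Du\|_n\le Cr^{-1}\mu_0^{1/n}.
\]
Suppose that $\cH^d_\infty(X)\ge H>0$. By the Vitali covering lemma there is $x\in X$ such that
\[
\int_{\B^n(x,\varrho)}|Du|^s\le CH^{-1}\varrho^d\|Du\|_s^s\qquad\text{for all }\varrho>0\text{ and }s\in\{n/2,n\}.
\]
The bound $u(x)\le C\int|Du(z)||x-z|^{1-n}dz$ and H\"older's inequality give
\[
1\le C\mu_0^{1/n}\sum_{\varrho\in2^{\Z}}\min\bigl\{\varrho^{-1},\ \varrho^{-1}(\varrho^d/H)^{2/n},\ r^{-1}(\varrho^d/H)^{1/n}\bigr\}.
\]
For $d=j>n/2$, the first two entries bound the sum by $CH^{-1/j}$. For $d=2<n/2$, we use the last two entries and split at $\varrho=r^{n/(n-2)}$. This bounds the sum by $C(n,H)r^{-b/n}$.
\end{proof}

\begin{lemma}\label{lem:slices}
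We have $\cH^{n-2}(Y)=0$. For every coordinate projection $P\colon\R^n\to\R^{n-j-1}$ and almost every $c$, we have $\cH^j(f^{-1}(Y\cap P^{-1}\{c\}))=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:content}, $Y$ is the union of the sets
\[
Y_i=\{y\in Y:\liminf_{r\to0}r^{-b}\mu(\B^n(y,r))>1/i\}.
\]
Since $b<n$, each $y\in Y_i$ has arbitrarily small radii $r$ with $\mu(\B^n(y,10r))\le10^n\mu(\B^n(y,r))$. Since $|Y|=0$, there are open sets $O\supset Y$ with $\mu(O)$ arbitrarily small. The Vitali lemma gives disjoint balls $B_a\subset O$, of radii $r_a<1$, such that the balls $5B_a$ cover $Y_i$ and
\[
\sum_a\bigl(r_a^b+\mu(10B_a)\bigr)\le(i+10^n)\mu(O).
\]
Hence $\cH^b(Y_i)=0$. By Lemma \ref{lem:content} and Young's inequality, the upper integral in $c$ of $\cH^j_\infty(f^{-1}(Y_i\cap P^{-1}\{c\}))$ is at most
\[
C\sum_ar_a^{n-j-1}\mu(10B_a)^{j/n}\le C\sum_a\bigl(r_a^{n-n/(n-j)}+\mu(10B_a)\bigr).
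\]
As $n-j\ge(n-2)/2$, the exponent of $r_a$ is at least $b$. So the upper integral is zero.
\end{proof}

\begin{lemma}\label{lem:separate}
If $S\subset Y$ is compact and $O\Subset\Omega$ is a ball, then $O\setminus f^{-1}S$ is connected.
\end{lemma}

\begin{proof}
For compact $T\subset\R^n$ put $h^i(T)=H^i_c(O\cap f^{-1}(S\cap T))$. These groups are continuous in $T$, have Mayer--Vietoris sequences, and vanish on points for $i\ge j$. Translate the dyadic grid so that every $(j+1)$-dimensional face of every dyadic cube lies in a plane $P^{-1}\{c\}$ for which Lemma \ref{lem:slices} holds.

We claim that $h^i(T)=0$ whenever $j\le i\le n-1$ and $T$ is a finite union of dyadic faces of dimension at most $i+1$. For $i=j$ this holds because $f^{-1}(S\cap T)$ has dimension less than $j$. For $i>j$, take a class in $h^i(T)$ and subdivide $T$ so finely that the class vanishes on every face. Add the maximal faces one at a time. Each meets the union of its predecessors in faces of dimension at most $i$. By induction and Mayer--Vietoris, \eqref{eq:glue} is injective at every step, so the class is zero.

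The case $i=n-1$ gives $H^{n-1}_c(O\cap f^{-1}S)=0$. The lemma follows by Alexander duality.
\end{proof}

We return to all $n\ge3$. The first step of the next proof is a classical argument from the theory of acyclic maps; compare \cite{McMillan}.

\begin{prop}\label{prop:pi1}
For every ball $B\Subset\Omega'$, the set $U=f^{-1}B$ is simply connected.
\end{prop}

\begin{proof}
Let $\widetilde U\to U$ be the universal cover. Let $S$ be the set of $y\in B$ such that this cover is nontrivial over $f^{-1}V$ for every ball $V\subset B$ containing $y$. It is closed in $B$.

We first show that $S\subset Y$. If $y\in B\setminus Y$, then $\dim F_y\le1$. So $F_y$ has arbitrarily fine finite open covers in $U$ whose nerve is a graph. For a fine enough cover, the inclusion of its union into $U$ factors through the nerve up to homotopy. Choose a ball $V\ni y$ with $f^{-1}V$ inside this union. The group $\pi_1(f^{-1}V)$ is perfect by Proposition \ref{prop:acyclic}. Its image in the fundamental group of the graph is perfect and free, hence trivial. Thus $y\notin S$.

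Consequently $\cH^{n-2}(S)=0$, and almost every translate of a piecewise linear disk misses $S$. So $B\setminus S$ is connected and simply connected. Connected open sets have connected preimages under $f$. Therefore the sections of $\widetilde U$ over the sets $f^{-1}V$ form a locally constant sheaf on $B\setminus S$. It is constant, and we obtain a section of $\widetilde U$ over $U\setminus f^{-1}S$.

Let $O\Subset U$ be a ball. The set $O\setminus f^{-1}S$ is dense in $O$, since $f^{-1}S$ is null. It is connected by Lemma \ref{lem:separate}, applied to $S\cap f(\overline O)$ when $n\ge5$. Hence the section extends uniquely over $O$. Thus $\widetilde U\to U$ has a global section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:acyclic} and \ref{prop:pi1} and the theorems of Hurewicz and Whitehead, $f^{-1}B$ is contractible for every ball $B\Subset\Omega'$. So every fiber is \emph{cell-like}: it is contractible in each of its neighborhoods.

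We now use the cell-like approximation theorem. It states that a proper surjection with cell-like fibers between open subsets of $\R^n$ can be approximated by homeomorphisms within any positive continuous error function. It is due to Armentrout \cite{Armentrout} and Siebenmann \cite{Siebenmann} for $n\ne4$, and to Quinn \cite{Quinn} for $n=4$. Applying it to $f\colon f^{-1}V\to V$ proves the theorem.
\end{proof}

\section{The examples}

\subsection{A Lipschitz example}\label{sec:lip}

Let $\T$ be the torus obtained from $[-1,1]^2\subset\C$ by identifying opposite sides. The sides become two circles $\Gamma_1,\Gamma_2$ that cross once. Define
\[
\phi\colon\T\setminus\{0\}\to\C,\qquad\phi(\xi)=\frac{1-|\xi|_\infty}{\xi}.
\]
This map is proper and locally Lipschitz. It sends $\Gamma_1\cup\Gamma_2$ to $0$ and the rest homeomorphically onto $\C\setminus\{0\}$. Its Jacobian is $(1-|\xi|_\infty)|\xi|^{-4}$. Put
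\[
\Omega=(\T\setminus\{0\})\times\R^{n-2},\qquad f_0=\phi\times\id\colon\Omega\to\R^n.
\]
A standard torus in $\R^n$ has trivial normal bundle, so $\Omega$ is diffeomorphic to a domain in $\R^n$. Orientation-preserving diffeomorphisms do not affect local integrability, and we work in the product coordinates. The map $f_0$ is admissible and locally Lipschitz, and
\begin{equation}\label{eq:K0}
K_{f_0}\le C(1-|\xi|_\infty)^{-1}\quad\text{locally}.
\end{equation}
Thus $K_{f_0}\in L^p_\loc$ for all $p<1$.

\begin{lemma}\label{lem:topology}
There is an orientation-preserving diffeomorphism $\Theta$ of $\R^n$ with the following property. If $f$ is a uniform limit of maps $f_g=f_0\circ h_g$, where the $h_g$ are homeomorphisms of $\Omega$, then $f$ is a proper monotone surjection and $H_k((\Theta\circ f)^{-1}\B^n;\R)\ne0$ for $1\le k\le n-2$.
\end{lemma}

\begin{proof}
The map $f$ is within bounded distance of a proper map, hence proper. Pass to a subsequence with $|f_g-f|\le2^{-g-2}$. Then $f^{-1}\{y\}$ is the decreasing intersection of the nonempty continua $f_g^{-1}\overline{\B^n(y,2^{-g})}$. So $f$ is monotone and onto.

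For each $k$ choose in $\B^{n-2}$ a $(k-1)$-sphere $S_k$ (a single point if $k=1$) and an $(n-1-k)$-disk $D_k$. We require that they meet transversally in exactly one point, interior to $D_k$, and that the pairs for different $k$ are disjoint. Take a smooth $\psi\colon\R^{n-2}\to\R$ with $\psi=0$ on all $S_k$ and $\psi=2$ on all $\partial D_k$. Put $\Theta(\xi,y)=(\xi+\psi(y),y)$.

The $k$-cycle $a=\Gamma_1\times S_k$ and the $(n-k)$-chain $b=\Gamma_2\times D_k$ have intersection number $\pm1$. The map $\Theta f_0$ sends $a$ into $\B^n$ and $\partial b$ outside $\overline{\B^n}$. For large $g$, the map $\Theta f$ does the same with $h_g^{-1}a$ and $\partial(h_g^{-1}b)$. These chains still have intersection number $\pm1$. Hence $h_g^{-1}a$ does not bound in $(\Theta f)^{-1}\B^n$.
\end{proof}

The map $\Theta\circ f_0$ proves Theorem \ref{thm:examples} when $p_*(n,q)=1$.

\subsection{Schemes}

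From now on $n=2m+1$, $q<\infty$ and $p<q/(q-1)$. Increasing $p$ and $q$ if necessary, we assume that $p>1$ and $q>n$. Put $N=n-2$ and $\gamma=q(p-1)/p$. Then
\begin{equation}\label{eq:exponents}
\gamma<1,\qquad m(p-1)<\tfrac12,\qquad p<\tfrac32.
\end{equation}
The construction has a large integer parameter $\lambda$. Constants $C,c$, and those implicit in $\approx$, depend only on $n,p,q$. Constants $C_\lambda$ may also depend on $\lambda$.

Write the points of $Q=[-1,1]^n$ as $(y,s,z)\in\R^N\times\R\times\R$, and put $x=(y,s)\in Q_0=[-1,1]^{n-1}$. In the application, $f_0$ collapses the $s$-lines of the hyperplane $z=0$. A \emph{cell} is an affine injection $T\colon Q\to Q$ of the form
\[
T(y,s,z)=(y_0+Ay+zv,\ s_0+\tau s,\ \zeta z),\qquad\tau,\zeta>0.
\]
Its \emph{base} is $T(Q_0\times\{0\})$. A \emph{scheme} $(G,\Sigma,\cT)$ consists of:
\begin{itemize}
\item two bi-Lipschitz homeomorphisms $G,\Sigma$ of $Q$ that fix $\partial Q$ pointwise, where $\Sigma(y,s,z)=(y,\sigma(y,s,z),z)$;
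\item a countable family $\cT$ of cells whose images have disjoint interiors, whose condition numbers are bounded, and whose bases cover almost all of $Q_0\times\{0\}$.
\end{itemize}

To \emph{insert} a scheme $(G',\Sigma',\cT')$ in a cell $T\in\cT$, replace $G$ and $\Sigma$ on $T(Q)$ by $GTG'T^{-1}$ and $\Sigma T\Sigma'T^{-1}$, and replace $T$ by the cells $TT'$, $T'\in\cT'$. We may do this in many cells at once, provided the inserted schemes have uniformly bounded bi-Lipschitz constants and condition numbers. The result is a scheme. For a new cell, the maps that play the roles of $GT$ and $\Sigma T$ are
\begin{equation}\label{eq:compose}
(GT)(G'T')\qquad\text{and}\qquad(\Sigma T)(\Sigma'T').
\end{equation}

We attach to cells positive numbers $r,\eps,V$, their \emph{data}, such that almost everywhere in $Q$:
\begin{enumerate}
\item[(D1)] all singular values of $D(GT)$ are $\approx r$;
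\item[(D2)] $V\le C|\det A|\,\partial_s(\sigma\circ T)$ and $\partial_s(\sigma\circ T)\le C$;
\item[(D3)] $|A|\le C\eps$, $|v|\le C\zeta$ and $\eps\le\zeta$.
\end{enumerate}
The data of $TT'$ are the products of the data of $T$ and $T'$. By \eqref{eq:compose}, (D1)--(D3) persist with larger constants. Before Section \ref{sec:iterate} we make only boundedly many rounds of insertions, so these constants remain independent of $\lambda$. The \emph{energies} of a cell are
\[
E_1=r^n(\eps^N/V)^p,\qquad E_2=r^n(\eps/r)^q,\qquad
E_3=E_1^{1/p}E_2^{1-1/p}=r^{n-\gamma}\eps^{N+\gamma}/V.
\]
They are multiplicative. The first two will control $\int K_f^p$ and $\int|Df|^q$. A cell is \emph{$j$-thin} if the first $j$ columns of $A$ have length at most $C\eps/\lambda$.

We need three auxiliary constructions. Put $\beta=n-15/8$.

\smallskip\noindent\emph{Whitney boxes.} An open convex set $P\subset Q_0$ is tiled by Whitney cubes $x_a+t_aQ_0$ with $x_a+4t_aQ_0\subset P$. At most $Ct^{2-n}$ of them have dyadic size $t$, so $\sum t_a^\beta\le C$. The same count holds for the complement of a convex set in $Q_0$. We transfer these tilings to parallelepipeds by affine maps.

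\smallskip\noindent\emph{A packing.} On $\R^{n-1}$ let
\[
\|x\|=|x|_\infty+\eta|x|_1,\qquad d(x)=1-\|x\|,\qquad D=\{d>0\}.
\]
The Whitney cubes of $Q_0\setminus\overline D$ have size at most $C\eta$, so they satisfy $\sum t_a^\beta\le C\eta^{1/8}$. Fix a small $\eta=\eta(n)>0$ for which this sum is at most $1/2$. Place a homothetic copy of $D$ in each Whitney cube of the interior of $Q_0$. Repeat in the Whitney cubes of what is left of each cube, and so on. We obtain disjoint sets $x_a+t_aD$ that cover almost all of $Q_0$, with
\begin{equation}\label{eq:packing}
x_a+4t_aQ_0\subset Q_0,\qquad\sum_at_a^\beta\le C.
\end{equation}
The function $d$ is affine on each of finitely many convex cones. There all its partial derivatives have absolute value between $\eta$ and $2$.

\smallskip\noindent\emph{The collar scheme} $\cN(\alpha,\alpha')$, for $0<\alpha,\alpha'\le1$. Let $\varrho(x)=(1-|x|_\infty)/2$. Take $\Sigma=\id$ and $G(x,z)=(x,g_x(z))$. Here $g_x$ is odd, $g_x(\alpha\varrho)=\alpha'\varrho$, $g_x(z)=z$ for $z\ge2\varrho$, and $g_x$ is affine on $[0,\alpha\varrho]$ and on $[\alpha\varrho,2\varrho]$. The cells are $T(x,z)=(x_a+t_ax,\alpha t_az)$, one for each Whitney cube of the interior of $Q_0$. Then $GT(x,z)=(x_a+t_ax,\alpha't_az)$.

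\smallskip
Finally, let $\omega(z)=\min(1,2-2|z|)$ and $\kappa=\lceil\log^2\lambda\rceil$.

\subsection{Contracting and folding}

Each of the next two schemes makes one more direction thin.

\begin{lemma}[Contraction]\label{lem:contract}
Let $0\le j<m$. There is a scheme with data whose cells are of two kinds. The cells of the first kind satisfy
\[
\sum E_1\le C\kappa^p\lambda^{p-1},\qquad\sum E_3\le C\kappa,
\]
and on insertion in a $j$-thin cell they give $(j+1)$-thin cells. The cells of the second kind satisfy $\sum(E_1+E_3)\le Ce^{-c\kappa}$.
\end{lemma}

\begin{proof}
Write $x=(y',w)$, where $y'=(y_{j+1},\dots,y_N)$ and $w=(y_1,\dots,y_j,s)$.

\emph{Step 1: a map of $D$.} On $D$ put
\[
R=d(0,w),\qquad\theta=\min(\lambda d/R,\kappa),\qquad G_D(y',w)=(e^{-\theta}y',w).
\]
We have $0<d\le R\le1$ and $\eta|y'|_1\le R-d\le C|y'|$. Hence $|y'|\le CR$ and $|y'||\nabla\theta|\le C\lambda$. Also $\theta$ is nonincreasing along rays in $y'$, so the Jacobian of $G_D$ is at least $e^{-N\kappa}$. Thus $G_D$ is a bi-Lipschitz homeomorphism of $D$, and it extends by the identity to $\partial D$.

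Divide $D$ into the levels $\{k<\lambda d/R<k+1\}$, $0\le k<\kappa$, and the level $\{\lambda d/R>\kappa\}$, for which we put $k=\kappa$. Cut each level into boundedly many convex \emph{pieces} on which $d$ and $R$ are affine. Write $\rho=e^{-k}$ and $\Lambda(y',w)=(y'/\lambda,w)$.

To each piece we attach a linear map $M$, block diagonal with respect to $(y',w)$. Its $w$-block is $\rho/\lambda$ times the identity. For $k=\kappa$ its $y'$-block is the identity. For $k<\kappa$, let $\nu=\nabla_{y'}d$, a constant vector with $|\nu|\approx1$. The $y'$-block then sends $e_{j+1}$ to $\nu/(\lambda|\nu|)$, and the other basis vectors to an orthonormal basis of $\nu^\perp$. We claim that
\begin{equation}\label{eq:singular}
\text{all singular values of }\Lambda\,DG_D\,M\text{ are }\approx\rho/\lambda\text{ on the piece.}
\end{equation}
This is clear for $k=\kappa$. For $k<\kappa$ we have $d\le R/2$, so $|y'|\approx R$ and $-\nu\cdot y'\ge\eta|y'|_1\ge cR$. The matrix is block triangular. Its $w$-block is $\rho/\lambda$ times the identity, and its off-diagonal block has norm at most $C\rho^2/\lambda$. Since $\nabla_{y'}\theta=\lambda\nu/R$, the columns of its $y'$-block are $e^{-\theta}/\lambda$ times the following vectors: an orthonormal basis of $\nu^\perp$, and $\nu/(\lambda|\nu|)-|\nu|y'/R$. The last vector is bounded, and its component along $\nu$ is at least $c$. This proves \eqref{eq:singular}.

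Tile $\R^{n-1}$ by translates of $M(Q_0)$. A piece meets at most $C(\lambda/\rho)^{j+1}$ tiles. Indeed, for $k<\kappa$ we have $|d-kR/\lambda|\le1/\lambda$ on the piece. So as $w$ ranges over a cube of side $2\rho/\lambda$, the quantity $\nu\cdot y'$ stays in an interval of length $C/\lambda$. Decompose the intersection of the piece with each tile into Whitney boxes.

\emph{Step 2: reparametrizing $s$.} Let $\chi(u)=\min(1,\max(0,\lambda u/\kappa))$. Let $\xi$ be a fixed Lipschitz cutoff, equal to $1$ on $Q_0$ and to $0$ outside $2Q_0$. Put
\[
\psi(y,s)=\xi(y,s)\sgn(s)\bigl(\chi(d(y,0))-\chi(d(y,s))\bigr).
\]
This function is Lipschitz. Since $d$ decreases in $|s|$ at rate at least $\eta$, we have $-C\le\partial_s\psi\le C\lambda$ everywhere, and $\partial_s\psi\ge\eta\lambda/\kappa$ on the levels $k<\kappa$. With the packing \eqref{eq:packing} and a small constant $c_1$, define
\[
\sigma_0(x)=s+c_1\sum_at_a^{5/4}\psi\bigl((x-x_a)/t_a\bigr).
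\]
For $t_a$ in a fixed dyadic range, the cubes $x_a+2t_aQ_0$ have bounded overlap. Summing a geometric series, we see that $\sigma_0$ is Lipschitz and $1/2\le\partial_s\sigma_0\le C\lambda$. Moreover $\sigma_0=s$ on $\partial Q_0$, and
\begin{equation}\label{eq:boost}
\partial_s\sigma_0\ge c\,t_a^{1/4}\lambda/\kappa\quad\text{on the levels $k<\kappa$ of }x_a+t_aD.
\end{equation}

\emph{Step 3: the scheme.} Divide $Q_0$ into $\lambda^{N-j}$ translates of $\Lambda Q_0$. Transfer the packing and $\sigma_0$ to each of them, and transfer $G_D$ and the Whitney boxes of Step 1 to each copy of $D$. This defines $\sigma_0$ and a bi-Lipschitz map $G_0$ on $Q_0$. Extend $G_0$ by the identity outside $Q_0$, and put
\[
G(x,z)=\bigl(\omega(z)G_0(x/\omega(z)),z\bigr),\qquad\sigma=s+\omega(z)(\sigma_0-s).
\]
Each box is a translate of $t\Lambda M(Q_0)$, where $t$ is the product of the packing and Whitney factors. Make it the base of a cell with $v=0$ and $\zeta=t/\lambda\le1/2$, and insert $\cN(1,\rho)$ in this cell. Absorb the new Whitney factor into $t$. The resulting cells of level $k$ satisfy
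\begin{equation}\label{eq:count}
\sum t^\beta\le C\lambda^{N-j}(\lambda/\rho)^{j+1}=C\lambda^{n-1}\rho^{-j-1}.
\end{equation}
By \eqref{eq:singular} and \eqref{eq:boost}, conditions (D1)--(D3) hold at every level with
\[
r=t\rho/\lambda,\qquad\eps=t/\lambda,\qquad V=t^{n-3/4}\lambda^{1-n}\rho^{j+1}/\kappa.
\]
For (D2), note that $\tau=t\rho/\lambda$. Also $|\det A|\tau$ equals $t^{n-1}\lambda^{-n}\rho^{j+1}$ for $k<\kappa$, and is $\lambda$ times larger for $k=\kappa$.

Thus $\eps^N/V=t^{-5/4}\lambda\kappa\rho^{-j-1}$. Since $n-5p/4\ge\beta$, \eqref{eq:count} gives at level $k$
\[
\sum E_1\le C\kappa^p\lambda^{p-1}\rho^{\,n-(j+1)(p+1)},\qquad
\sum E_3\le C\kappa\rho^{\,n-2(j+1)-\gamma}.
\]
As $j+1\le m$, the exponents of $\rho$ are at least $1/2$ and $1-\gamma>0$ by \eqref{eq:exponents}. Declare the levels $k<\kappa$ to be of the first kind and the level $\kappa$ to be of the second kind. The energy bounds follow.

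For a cell of the first kind, the first $j$ columns of $A$ are $(t\rho/\lambda)e_i$, and column $j+1$ has length $t/\lambda^2$. This gives the statement on thinness.
\end{proof}

\begin{lemma}[Folding]\label{lem:fold}
Let $0\le j<N$. There is a scheme with data such that $\sum E_1\le C\lambda^{2p}$ and $\sum E_3\le C\lambda^2$. On insertion in a $j$-thin cell, all its cells give $(j+1)$-thin cells.
\end{lemma}

\begin{proof}
Let $\Lambda$ now divide the coordinate $y_{j+1}$ by $\lambda$ and fix the others. Let $W=\frac14t_a\,d((x-x_a)/t_a)$ on each set $x_a+t_aD$ of the packing, and $W=0$ elsewhere. Divide $Q_0$ into $\lambda$ translates of $\Lambda Q_0$ and transfer $W$ to each. We get a Lipschitz function $W\colon Q_0\to[0,1/4]$ that vanishes on $\partial Q_0$. Put $\Sigma=\id$ and
\[
G(x,z)=(x,z+\omega(z)W(x)).
\]

Each copy of $D$ splits into boundedly many convex pieces on which $W$ is affine. On a piece, $b=\partial_{j+1}W$ satisfies $c\lambda\le|b|\le\lambda/2$, and the other partial derivatives are bounded. Tile each piece by Whitney boxes, which are translates of $t\Lambda Q_0$. Divide each box into $\lambda^{n-1}$ congruent boxes. On each of these take the cell
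\[
T(x,z)=\bigl(x_0+(t/\lambda)\Lambda x+zv,\ \zeta z\bigr),\qquad
v=-\sgn(b)(t/\lambda)e_{j+1},\quad\zeta=t|b|/\lambda.
\]
It lies over the doubled Whitney box, hence over the piece, and $\zeta\le1/2$. All cells over one piece have the same ratio $v/\zeta$, so their interiors are disjoint. Summed over all cells, $\sum t^\beta\le C\lambda^n$.

The map $GT$ is affine. Its columns are $t/\lambda$ times the vectors
\[
e_i+(\partial_iW)e_n\ \ (i\ne j+1,n),\qquad\lambda^{-1}e_{j+1}+(b/\lambda)e_n,\qquad-\sgn(b)e_{j+1}.
\]
So (D1)--(D3) hold for large $\lambda$ with $r=\eps=t/\lambda$ and $V=t^{n-1}\lambda^{-n}$. Then $E_1=t^{n-p}\lambda^{2p-n}$ and $E_3=t^{n-1}\lambda^{2-n}$, which gives the energy bounds. The matrix $A$ is diagonal, with entry $\eps/\lambda$ in position $j+1$ and entries $\eps$ elsewhere. This gives the statement on thinness.
\end{proof}

\begin{prop}\label{prop:generator}
There are schemes with data, one for each large $\lambda$, such that $\zeta=\eps$ for every cell and $\sum(E_1+E_2)\to0$ as $\lambda\to\infty$. The constants in \textup{(D1)--(D3)} do not depend on $\lambda$.
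\end{prop}

\begin{proof}
Start with the contraction scheme for $j=0$. For $j=1,\dots,m-1$ in turn, insert the contraction scheme in all cells of the first kind from the previous round. Set aside the cells of the second kind. Their total energies $E_1$ and $E_3$ are at most $C\lambda^Ce^{-c\kappa}$, which tends to zero.

The remaining cells are $m$-thin. Insert in them the folding schemes for $j=m,\dots,N-1$ in turn. There are $N-m=m-1$ such rounds. The resulting cells are $N$-thin, so we may replace their datum $\eps$ by $\eps/\lambda$. This multiplies $E_1$ by $\lambda^{-Np}$ and $E_3$ by $\lambda^{-N-\gamma}$. Since $N=2m-1$, these cells satisfy
\begin{align*}
\sum E_1&\le C\kappa^{mp}\lambda^{m(p-1)+2(m-1)p-Np}=C\kappa^{mp}\lambda^{m(p-1)-p},\\
\sum E_3&\le C\kappa^m\lambda^{2(m-1)-N-\gamma}=C\kappa^m\lambda^{-1-\gamma}.
\end{align*}
Both bounds tend to zero by \eqref{eq:exponents}.

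Next insert $\cN(\eps/\zeta,1)$ in every cell. This is allowed, since $\zeta\le C_\lambda|A|\le C_\lambda\eps$. A new cell with Whitney factor $t$ has data $(tr,t\eps,t^{n-1}V)$ and satisfies $\zeta=\eps$. The sums of $E_1$ and $E_3$ grow by at most a factor $C$.

Finally, let $L=\lceil(E_2/E_1)^{1/p}\rceil$ for each cell. Insert in it the scheme with $G=\Sigma=\id$ and $L^{n-1}$ cells of the form $(x_0+x/L,z/L)$, each with data $(1/L,1/L,L^{1-n})$. The new cells have total energies $L^{p-1}E_1\le2(E_1+E_3)$ and $E_2/L\le E_3$.
\end{proof}

\subsection{Iteration}\label{sec:iterate}

\begin{prop}\label{prop:local}
There are bi-Lipschitz homeomorphisms $h_g$ of $Q$, $g\ge0$, fixing $\partial Q$ pointwise and with $h_0=\id$, that have the following property. Let $F\colon Q\to\R^n$ be Lipschitz, with
\[
|DF|\le1,\qquad|\partial_sF|\le|z|,\qquad J_F\ge c_0|z|\quad\text{almost everywhere}.
\]
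Then the maps $F_g=F\circ h_g$ satisfy $\|F_{g+1}-F_g\|_{W^{1,q}}\le C2^{-g}$. Their limit $F_\infty$ has positive Jacobian almost everywhere, and $\int_QK_{F_\infty}^p\le Cc_0^{-p}$.
\end{prop}

\begin{proof}
Take the scheme $(G,\Sigma,\cT)$ of Proposition \ref{prop:generator}, and let $\delta=\sum(E_1+E_2)$. Let $Q'$ be the complement in $Q$ of its cells. We first show that
\begin{equation}\label{eq:frame}
\int_{Q'}|z|^{-p}<\infty.
\end{equation}
Every slice of a cell at a fixed height has the same measure as its base, and the bases fill $Q_0$. So the slice of $Q'$ at height $z$ has the total measure of the bases of the cells with $\zeta<|z|$. The integral is therefore at most $C\sum|\mathrm{base}|\,\zeta^{1-p}$. Since $\zeta=\eps$, the scheme is bi-Lipschitz, and the condition numbers are bounded, we have $|\mathrm{base}|\le C_\lambda\eps^{n-1}$, $V\le C_\lambda\eps^{n-1}$ and $\eps\le C_\lambda r$. Each term of the sum is thus at most $C_\lambda E_1$, which proves \eqref{eq:frame}.

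Start from the identity scheme, with one cell, and insert $(G,\Sigma,\cT)$ in all cells $g$ times. Call the result $(G_g,\Sigma_g,\cT_g)$, and put $h_g=\Sigma_gG_g^{-1}$. Over $\cT_g$ the sums of $E_1$ and of $E_2$ are at most $\delta^g$.

For $T\in\cT$, the matrix $D(\Sigma T)$ is block triangular with respect to $((y,z),s)$. Its diagonal blocks have norms at most $C\eps\le C$ and $C$, and its off-diagonal block has norm at most $C_\lambda$. Now let $T\in\cT_g$, with data $r,\eps,V$. By \eqref{eq:compose}, the $(y,z)$-block of $D(\Sigma_gT)$ has norm at most $C^g\eps$, and the whole matrix has norm at most $C_\lambda C^g$. The last coordinate of $\Sigma_gT$ is $\eps z$. The assumptions on $F$ therefore give
\[
|D(F\Sigma_gT)|\le C_\lambda C^g\eps,\qquad|J_{F\Sigma_gT}|\ge C^{-g}c_0\eps^2V|z|.
\]
The singular values of $D(G_gT)$ lie between $C^{-g}r$ and $C^gr$. On $G_gT(Q)$ we have
\[
F_g=(F\Sigma_gT)(G_gT)^{-1},\qquad F_{g+1}=(F\Sigma_gT)\,\Sigma G^{-1}(G_gT)^{-1}.
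\]
Both maps have differential bounded by $C_\lambda C^g\eps/r$ there, and they agree outside the union of these sets. Hence
\[
\int_Q|DF_{g+1}-DF_g|^q\le C_\lambda C^g\sum_{\cT_g}E_2\le C_\lambda(C\delta)^g.
\]

At the point $G_gTG(y,s,z)$, the same estimates give $J_{F_{g+1}}>0$ and
\[
K_{F_{g+1}}\le\frac{C_\lambda C^g\eps^N}{c_0V|z|}.
\]
On $G_gTG(Q')$ all later maps agree with $F_{g+1}$. By \eqref{eq:frame}, the integral of $K_{F_{g+1}}^p$ over this set is at most $C_\lambda C^gc_0^{-p}E_1(T)$.

These sets, over all $g$ and $T\in\cT_g$, cover almost all of $Q$. Indeed, (D2) and (D3) give $V\le C^g\eps^N$, so the sets $G_gT(Q)$, $T\in\cT_g$, have total measure at most $C^g\sum r^n\le C^g\sum E_1\le(C\delta)^g$, with larger constants $C$.

None of the constants $C$ depends on $\lambda$. Fix $\lambda$ so large that $C\delta\le2^{-q}$, and sum over $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
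The case $p_*(n,q)=1$ was settled in Section \ref{sec:lip}. In the remaining case we modify $f_0$ near the hypersurfaces $\Gamma_i\times\R^{n-2}$.

Use positively oriented flat coordinates $(y,s,z)$ along each of them. Here $y\in\R^{n-2}$, the coordinate $s\in(-1,1)$ runs along $\Gamma_i$ from the crossing point back to itself, and $z$ is normal to $\Gamma_i$. The two regions $\{|z|<1-|s|\}$ are disjoint, and in them $1-|\xi|_\infty=|z|$. Tile $\R^{n-2}\times(-1,1)$ by Whitney cubes $x_a+t_aQ_0$. The cubes $Q_a=(x_a,0)+t_aQ$ lie in these regions. Over any bounded set, $\sum t_a^{n-p}<\infty$, because $p<2$.

The map $F=(Ct_a)^{-1}f_0((x_a,0)+t_a\,\cdot)$ satisfies the assumptions of Proposition \ref{prop:local} with $c_0\approx t_a$. Transfer the homeomorphisms $h_g$ to every $Q_a$ and extend them by the identity to $\Omega$. Since $q>n$, the maps $f_0\circ h_g$ converge uniformly and in $W^{1,q}_\loc$ to a map $f$. It has positive Jacobian almost everywhere, and
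\[
\int_{Q_a}K_f^p\le Ct_a^{n-p}.
\]
Outside the cubes $f=f_0$, and $1-|\xi|_\infty$ is at least a constant times the distance from $\xi$ to the crossing point. By \eqref{eq:K0} and $p<2$, the function $K_f^p$ is locally integrable there too. Thus $K_f\in L^p_\loc(\Omega)$. By Lemma \ref{lem:topology}, the map $\Theta\circ f$ has all the required properties.
\end{proof}

\end{document}
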